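# Random multiplication reaches uniform measure in nearly linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

Given any $k$ generators of a finite group $G$ and a bound $n\ge\log|G|$, we produce a nearly uniform random element of $G$, and an expanding generating set of size $O(n)$, with $O(k+n\log n\log\log n)$ group operations. The best general bound was $O(kn+n^2)$, due to Cooperman and Dixon, and $\Omega(k+n)$ operations are necessary. It follows that every element of every finite group has a straight-line program of length $(\log|G|)^{1+o(1)}$ over every generating set. This improves the quadratic bound in the Reachability Lemma of Babai and Szemerédi to the optimal exponent. The algorithm is a variant of Diaconis's urn that favours recently added balls. The proof uses neither the classification of finite simple groups nor property (T).

## 1. Introduction

Diaconis proposed the following model for generating a finite group by random multiplication. An urn contains balls labelled by generators of $G$. We repeatedly draw two balls and add a new ball labelled by their product. Abrams, Landau, Landau, Pommersheim and Zaslow [1], and independently Siegmund and Yakir [16], proved that the contents of the urn become uniform. The question behind the model is a basic one in computational group theory: *how many multiplications are needed to obtain a random element of a group from its generators?*

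Logarithms are to base 2. A *straight-line program* starts from inputs $s_1,\dots,s_k$ and the identity $e$. Each instruction multiplies two earlier values or inverts one, and the *length* is the number of instructions. A *random program* is a probability distribution on such programs. It never inspects a group element, so it can be run in any black-box group. A random element is *$\varepsilon$-uniform* if it takes each value with probability between $(1-\varepsilon)/|G|$ and $(1+\varepsilon)/|G|$.

### Previous results

In this summary $n=\log|G|$ and the error is fixed.

- **Reachability.** Babai and Szemerédi [4] proved in 1984 that every element has a straight-line program of length at most $(1+n)^2$ over any generating set. Stober, Thumm and Weiß [19] recently obtained $O(n)$ for solvable groups. To my knowledge, no subquadratic bound was known for arbitrary groups and generating sets.
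- **Sampling.** Babai [3] gave the first polynomial-time algorithm, with exponent 5. The Fibonacci cube algorithm of Cooperman [7], analysed by Dixon [9], uses $O(kn+n^2)$ operations.
- **Few generators.** Lubotzky and Pak [14] related the product replacement algorithm [6] to property (T) for $\mathrm{Aut}(F_k)$, which was later proved for $k\ge5$ with computer assistance [12, 13]. Marcinkowski and Mizerka [15] obtain a nearly uniform element in $O(k^2n)$ steps by this approach. That is optimal for bounded $k$, but cubic when $k$ is of order $n$.

### New results

Call a list $x_1,\dots,x_w$ in $G$ *expanding* if $\frac1w\sum_i x_i$, acting by left translation, has norm at most $1/2$ on the functions on $G$ with sum zero. Alon and Roichman [2] showed that $O(\log|G|)$ uniform random elements give an expander. We construct such a list from arbitrary generators.

**Theorem 1.** *For all integers $k\ge1$ and $N\ge4$ there is a random program with $k$ inputs, $O(N)$ outputs and length*
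$$O(k+N\log N\log\log N)$$
*with the following property. For every finite group $G$ and every generating tuple $(s_1,\dots,s_k)$, the outputs form an expanding list with probability at least $1-|G|2^{-N}$.*

All implied constants are absolute.

**Corollary 2 (sampling).** *Given $k$ generators of $G$, a bound $n\ge\log|G|$ and $0<\varepsilon<1$, put $N=n+\log(1/\varepsilon)+4$. An $\varepsilon$-uniform element can be produced with $O(k+N\log N\log\log N)$ group operations. After a preprocessing of the same cost, which succeeds with probability at least $1-\varepsilon$, independent $\varepsilon$-uniform elements cost $O(N)$ multiplications each.*

**Corollary 3 (reachability).** *Every element of a finite group $G$ with $|G|\ge16$ has, over every generating set, a straight-line program of length*
$$O(\log|G|\cdot\log\log|G|\cdot\log\log\log|G|).$$

For fixed error, both corollaries are optimal up to the iterated logarithms. Section 7 gives the lower bounds and shows that Diaconis's original urn can need $\Omega(|G|)$ steps. It also treats the problem that motivated [1], that of sampling from a matrix algebra for the MeatAxe. Our constants are very large, so the results concern asymptotic complexity.

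### Idea of the proof

In the Fibonacci cube, the $t$-th element is a random product of about $t$ earlier elements. We instead group the earlier elements by age into $O(\log t\log\log t)$ blocks, and use a bounded number of random elements from each block.

We measure progress by the number of large singular values of a distribution on $G$. Lemma 5 shows that a bounded convolution power reduces this number by any prescribed constant factor. Lemma 7 shows that $w$ consecutive balls contract all but a $2^{-\Omega(w)}$ fraction of the dimensions of any subspace determined before they were made, apart from the dimensions that their own distributions fail to contract. Each age group therefore only has to deal with the few dimensions left by the older groups.

## 2. Notation

We identify $g\in G$ with left translation by $g$ on the real Hilbert space $\ell^2(G)$, and a probability measure $\sigma$ with the operator $\sum_g\sigma(g)g$. Then $\sigma\sigma'$ is the law of a product of independent samples, and $\sigma^*$ is the law of the inverse of a sample. These operators are contractions. They preserve the subspace $\ell^2_0(G)$ of functions with sum zero.

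For an operator $X$ on $\ell^2_0(G)$ and $\tau\ge0$, let
$$r(X,\tau)=\text{the number of singular values of }X\text{ greater than }\tau,$$
counted with multiplicity. For a measure, this always refers to the restriction to $\ell^2_0(G)$. We use two standard facts.

**(F1)** We can write $X=X'+X''$ with $\operatorname{rank}X'=r(X,\tau)$, $\|X'\|\le\|X\|$ and $\|X''\|\le\tau$.

**(F2)** $r(X+Y,\tau+\tau')\le r(X,\tau)+r(Y,\tau')$. In particular, $r(X+Y,\tau)\le r(X,\tau)+\operatorname{rank}Y$.

We write $\|X\|$ for the operator norm and $\|X\|_p$ for the Schatten norm, the $\ell^p$ norm of the singular values.

A probability measure $\sigma$ is *$\eta$-spread* if $\sigma(gH)\le1-\eta$ for every $g\in G$ and every proper subgroup $H$. If $\sigma$ is $\eta$-spread, then so is $\rho\sigma$ for every probability measure $\rho$, because
$$(\rho\sigma)(gH)=\sum_x\rho(x)\,\sigma(x^{-1}gH).$$

## 3. A spread measure in linear time

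The following construction adapts the cascade of expanders in Spielman's linear-time codes [18].

**Lemma 4.** *There is an absolute constant $\eta>0$ such that, after $O(k)$ multiplications, one can sample from an $\eta$-spread measure $\mu$ with $O(\log 2k)$ multiplications per sample. The procedure depends only on $k$.*

*Proof.* We use the existence of lossless expanders. There are constants $D$ and $0<\alpha<1$ such that, for each $i\ge1$, some bipartite graph has the following properties:

- it has $2^i$ left vertices, each of degree at most $D$, and $2^{i-1}$ right vertices;
- every set $S$ of at most $\alpha2^i$ left vertices has at least $\frac34D|S|$ neighbours.

For large $i$, random graphs provide these; see [10, §2], and [5, 10] for explicit constructions. For the remaining $i$, the second condition is vacuous once $\alpha$ is small enough. Since $\frac34>\frac12$, for every such nonempty $S$ there is a right vertex joined to $S$ by exactly one edge.

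Pad the generators with copies of $e$ to a list $\Lambda_h$ of length $2^h<2k$. Given $\Lambda_i$, place its entries on the left vertices of the $i$-th graph. Define $\Lambda_{i-1}$ by taking, at each right vertex, the product of its neighbours in a fixed order. Computing all the lists takes $O(k)$ multiplications.

Let $\pi_i$ be the measure that chooses $e$ with probability $1/2$ and otherwise chooses a uniform entry of $\Lambda_i$. Put $\mu=\pi_0\pi_1\cdots\pi_h$ and $\eta=\alpha/4$.

Fix a proper subgroup $H$. Let $i_0$ be the least index such that $\Lambda_{i_0}$ has an entry outside $H$. It exists because $\Lambda_h$ generates $G$. More than an $\alpha$ fraction of the entries of $\Lambda_{i_0}$ lie outside $H$. This is clear if $i_0=0$. If it failed with $i_0>0$, some entry of $\Lambda_{i_0-1}$ would be a product with exactly one factor outside $H$, and so would itself lie outside $H$.

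Take independent $y_i\sim\pi_i$, and define random cosets by $C_{h+1}=H$ and $C_i=y_iC_{i+1}$. Then $\mu(gH)=\Pr(C_0=gH)$. Call a value of $C_i$ *heavy* if it has probability greater than $1-\eta$, and suppose that $C_0$ has a heavy value.

The largest point probability cannot increase from $C_{i+1}$ to $C_i$, so each $C_i$ has a heavy value. The variable $C_i$ takes the heavy value of $C_{i+1}$ with probability greater than $(1-\eta)/2>\eta$, so this is also the heavy value of $C_i$. Hence $H$ is heavy for every $C_i$. But
$$\Pr(C_{i_0}\ne H)\ge\Pr(C_{i_0+1}=H)\Pr(y_{i_0}\notin H)>(1-\eta)\alpha/2>\eta,$$
a contradiction. ∎

From now on $\eta$ and $\mu$ are as in Lemma 4, and "spread" means $\eta$-spread.

## 4. A spectral growth lemma

The next lemma is a spectral form of the principle, going back to Freiman, that a set of very small doubling is close to a coset of a subgroup.

**Lemma 5.** *For every $K\ge1$ there is a positive integer $L$, independent of $G$, such that every spread measure $\sigma$ satisfies*
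$$r\big((\sigma^*\sigma)^L,\tfrac18\big)\le\frac1K\,r\big(\sigma,\tfrac12\big).$$

*Proof.* Put $\delta=\min(\eta/2,\,1/2000)$. We first prove that
$$r\big(\sigma,\sqrt{1-\delta}\big)\le0.999\;r\big(\sigma,\tfrac12\big).\tag{1}$$

Here we work on all of $\ell^2(G)$. The measure $M=\sigma^*\sigma$ is spread. Let $P\le Q$ be the spectral projections of $M$ for the intervals $(1-\delta,1]$ and $(\frac14,1]$. Their ranks are
$$a=r(\sigma,\sqrt{1-\delta})+1,\qquad b=r(\sigma,\tfrac12)+1.$$
If $a\le0.999\,b$, then (1) follows. So assume $b-a<a/999$. We show that $a=1$, which also gives (1).

*Step 1: a Schur product.* Since $P$ is a real polynomial in $M$, we have $P=\sum_g f(g)g$ with $f$ real and $f(g)=f(g^{-1})$. The matrix entries of $P$ are $f(xy^{-1})$, and $f(e)=a/|G|$. Put $\varphi=f/f(e)$.

The matrix $C=P/f(e)$ is positive semidefinite with unit diagonal, so $|\varphi|\le1$. Let $F=C\circ P$ be the entrywise product. Then $I-F=C\circ(I-P)$, so the Schur product theorem gives $0\le F\le I$. Also $F=\sum_g\varphi(g)f(g)g$. Therefore
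$$\operatorname{tr}(Pg)=a\varphi(g),\qquad\operatorname{tr}(Fg)=a\varphi(g)^2,\qquad\operatorname{tr}F=a.$$

*Step 2: $F$ is close to $P$.* By the definition of $P$,
$$\sum_gM(g)(1-\varphi(g))=\frac1a\operatorname{tr}P(I-M)\le\delta.\tag{2}$$
Since $1-\varphi^2\le2(1-\varphi)$, we get $\operatorname{tr}F(I-M)\le2\delta a$. Using $I-M\ge\frac34(I-Q)$ and $0\le F\le I$,
$$\operatorname{tr}F(I-P)=\operatorname{tr}F(I-Q)+\operatorname{tr}F(Q-P)\le\tfrac83\delta a+(b-a)\le\frac a{400}.$$
As $F$ and $P$ have the same trace, we also have $\operatorname{tr}P(I-F)\le a/400$.

For $g\in G$, the Cauchy–Schwarz inequality gives
$$|\operatorname{tr}(P(I-F)g)|\le\|P(I-F)^{1/2}\|_2\,\|(I-F)^{1/2}gP\|_2\le a/20,$$
$$|\operatorname{tr}((I-P)Fg)|\le\|(I-P)F^{1/2}\|_2\,\|F^{1/2}g\|_2\le a/20.$$
Since $P-F=P(I-F)-(I-P)F$, we conclude that $|\varphi(g)-\varphi(g)^2|\le1/10$. Thus, for every $g$,
$$\varphi(g)\le\tfrac18\quad\text{or}\quad\varphi(g)\ge\tfrac78.\tag{3}$$

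*Step 3: a subgroup.* Let $H=\{g:\varphi(g)\ge7/8\}$, which contains $e$. We have $\|(I-g)P\|_2^2=2a(1-\varphi(g))$, and hence
$$\sqrt{1-\varphi(gg')}\le\sqrt{1-\varphi(g)}+\sqrt{1-\varphi(g')}.$$
For $g,g'\in H$ this gives $\varphi(gg')\ge1/2$, so $gg'\in H$ by (3). Thus $H$ is a subgroup.

By (2) and (3), $1-M(H)\le\frac87\delta<\eta$. Since $M$ is spread, $H=G$. Finally, $P$ fixes the constants, so $\sum_g f(g)=1$. Therefore
$$|G|/a=\sum_g\varphi(g)\ge\tfrac78|G|,$$
which forces $a=1$. This proves (1).

*Step 4: iteration.* Choose $l$ with $(1-\delta)^l\le1/8$. Put $\sigma_0=\sigma$ and $\sigma_{i+1}=(\sigma_i^*\sigma_i)^l$. All these measures are spread, so by (1)
$$r(\sigma_{i+1},\tfrac12)\le r(\sigma_{i+1},\tfrac18)\le r(\sigma_i,\sqrt{1-\delta})\le0.999\,r(\sigma_i,\tfrac12).$$
Take $i\ge1$ with $0.999^i\le1/K$. Then $\sigma_i=(\sigma^*\sigma)^L$ with $L=l(2l)^{i-1}$, and the lemma follows. ∎

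## 5. Consecutive random elements contract a given subspace

We need a standard martingale estimate, which expresses the uniform smoothness of the Schatten classes. See [11] for sharp versions and their use for random matrix products. We include a proof.

**Lemma 6.** *Let $p\ge2$ be even and $u\ge p$. Let $Z_1,\dots,Z_u$ be matrix martingale differences with $\|Z_i\|_p\le b$ always. Then*
$$\big(\mathbb E\|Z_1+\dots+Z_u\|_p^p\big)^{1/p}\le2b\sqrt{pu}.$$

*Proof.* Assume $b>0$ and put $M_i=Z_1+\dots+Z_i$. Suppose that $\mathbb E\|M_{i-1}\|_p^p\le a^p$ for some $a\ge pb$.

Substitute $M_i=M_{i-1}+Z_i$ in $\|M_i\|_p^p=\operatorname{tr}(M_i^*M_i)^{p/2}$ and expand. The terms with exactly one factor $Z_i$ or $Z_i^*$ have mean zero. By Hölder's inequality, a term with $l$ such factors has absolute value at most $\|M_{i-1}\|_p^{p-l}b^l$, whose mean is at most $a^{p-l}b^l$. With $x=pb/a\le1$, we obtain
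$$\mathbb E\|M_i\|_p^p\le\sum_{l\ne1}\binom pl a^{p-l}b^l\le a^p(e^x-x)\le a^p(1+x^2)\le(a^2+2pb^2)^{p/2}.$$
The last step is Bernoulli's inequality. Starting from $a=pb$, induction gives
$$(\mathbb E\|M_u\|_p^p)^{2/p}\le p^2b^2+2upb^2\le4upb^2.\qquad∎$$

In the next lemma, the law of each element may depend arbitrarily on the preceding elements.

**Lemma 7.** *Let $w=mu$, where $m$ is a positive integer and $u$ is a positive multiple of $2048$. Let $g_1,\dots,g_w$ be random elements of $G$ adapted to a filtration $\mathcal F_0\subseteq\dots\subseteq\mathcal F_w$, and let $\nu_i$ be the conditional law of $g_i$ given $\mathcal F_{i-1}$. Put*
$$B_a=\frac1u\sum_{(a-1)u<i\le au}g_i,\qquad A=B_m\cdots B_2B_1.$$
*Then every $\mathcal F_0$-measurable contraction $X$ on $\ell^2_0(G)$ satisfies*
$$\mathbb E\,r(AX,2^{-m})\le\sum_{i=1}^w\mathbb E\,r(\nu_i,\tfrac18)+2^{-w/1024}\,\mathbb E\operatorname{rank}X.$$

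*Proof.* All operators here act on $\ell^2_0(G)$. By (F1), write $\nu_i=U_i+V_i$, where $U_i$ and $V_i$ are determined by $\nu_i$, $\operatorname{rank}U_i=r(\nu_i,\frac18)$ and $\|V_i\|\le\frac18$. With sums over the $a$-th block, put
$$B_a'=B_a-\frac1u\sum_iU_i=\frac1u\sum_iV_i+\frac1u\sum_i(g_i-\nu_i),$$
and let $A'=B_m'\cdots B_1'$. Replacing the factors one at a time shows that
$$\operatorname{rank}(A-A')\le\sum_{i=1}^w r(\nu_i,\tfrac18).\tag{4}$$

Let $p=u/1024$, an even integer. Condition on $\mathcal F_{(a-1)u}$, so that $Y=B_{a-1}'\cdots B_1'X$ is fixed. For $i$ in the $a$-th block, the operators $(g_i-\nu_i)Y$ are martingale differences with Schatten norm at most $2\|Y\|_p$. Lemma 6 and Minkowski's inequality give
$$\mathbb E\big[\|B_a'Y\|_p^p\,\big|\,\mathcal F_{(a-1)u}\big]^{1/p}\le\Big(\frac18+4\sqrt{p/u}\Big)\|Y\|_p=\frac14\|Y\|_p.$$
Since $\|X\|_p^p\le\operatorname{rank}X$, it follows that $\mathbb E\|A'X\|_p^p\le4^{-mp}\,\mathbb E\operatorname{rank}X$. Hence
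$$\mathbb E\,r(A'X,2^{-m})\le2^{mp}\,\mathbb E\|A'X\|_p^p\le2^{-w/1024}\,\mathbb E\operatorname{rank}X.$$
Combine this with (4) and (F2). ∎

## 6. The urn and the proof of Theorem 1

### The urn

We create balls $x_1,x_2,\dots\in G$. When $x_t$ is created, an earlier ball $x_i$ has *age* $t-i$. We group the balls by age on a geometric scale, much as in the exponential histograms of [8].

For $j\ge17$, let $m_j$ be the least power of two that is at least $2\log j$. Then $m_j<4\log j\le2^{j-11}$. Consequently
$$2048\ \text{ divides }\ 2^j/m_j,\qquad\sum_{j\ge17}2^{-m_j}\le\sum_{j\ge17}j^{-2}<\tfrac12.\tag{5}$$

At time $t$, let $J$ be the largest integer with $2^{J+1}\le t$. For $17\le j\le J$, *window $j$* consists of the $2^j$ balls with ages in $[2^j,2^{j+1})$. Divide it into $m_j$ blocks of consecutive balls, all of the same size. Let $A_j$ be the product of the empirical measures of these blocks, with younger blocks on the left. Define
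$$T_t=A_{17}A_{18}\cdots A_J\,\mu,$$
with $T_t=\mu$ if $J<17$. To sample from $T_t$, draw one ball uniformly from each block, multiply these from youngest to oldest, and multiply on the right by a sample from $\mu$. The measure $T_t$ is always spread, since $\mu$ is.

Let $L$ be the absolute constant given by Lemma 5 for $K=2^{64}$.

> **Urn rule.** At time $t$, draw independent samples $y_1,\dots,y_{2L}$ from $T_t$ and add the ball
> $$x_t=y_1^{-1}y_2\;y_3^{-1}y_4\cdots y_{2L-1}^{-1}y_{2L}.$$

The conditional law of $x_t$ given $x_1,\dots,x_{t-1}$ is $\nu_t=(T_t^*T_t)^L$. By Lemma 5, for every history,
$$r(\nu_t,\tfrac18)\le2^{-64}\,r(T_t,\tfrac12).\tag{6}$$

### Analysis

**Proposition 8.** *Let $c=2^{-13}$. Let $x_1,x_2,\dots$ be any random sequence whose conditional laws $\nu_t$ satisfy (6). Then, for every $t\ge1$,*
$$\mathbb E\,r(\nu_t,\tfrac18)\le|G|\,2^{-ct}.\tag{7}$$
*Moreover, if $N$ is a positive integer and $w=2^{13}(N+14)$, then $x_{w+1},\dots,x_{2w}$ is an expanding list with probability at least $1-|G|2^{-N}$.*

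*Proof.* We prove (7) by induction on $t$. Fix $t$, assume (7) at all earlier times, and put $\beta=|G|2^{-ct}$. By (6), it suffices to prove
$$\mathbb E\,r(T_t,\tfrac12)\le2^{64}\beta.\tag{8}$$
If $t<2^{18}$, then $ct<32$ and $2^{64}\beta\ge|G|$, so (8) is trivial. We may therefore assume $J\ge17$.

Put $S_{J+1}=\mu$ and $\tau_{J+1}=0$. For $j=J,J-1,\dots,17$, put
$$S_j=A_jS_{j+1},\qquad\tau_j=\tau_{j+1}+2^{-m_j}.$$
We claim that
$$\mathbb E\,r(S_j,\tau_j)\le\beta\,2^{4c2^j}\qquad(17\le j\le J+1).\tag{9}$$
For $j=J+1$, the right side is at least $|G|$, because $t<2^{J+2}$.

Suppose that (9) holds for $j+1$. By (F1), write $S_{j+1}=X+Y$ on $\ell^2_0(G)$, where
$$\operatorname{rank}X=r(S_{j+1},\tau_{j+1}),\qquad\|X\|\le1,\qquad\|Y\|\le\tau_{j+1}.$$
Since $\|A_jY\|\le\tau_{j+1}$, fact (F2) gives
$$r(S_j,\tau_j)\le r(A_jX,2^{-m_j}).$$

Window $j$ consists of the balls $x_i$ with $t-2^{j+1}<i\le t-2^j$. The operator $S_{j+1}$, and hence $X$, is determined by the balls with $i\le t-2^{j+1}$. So $X$ is determined before the first ball of window $j$ is made. By (5), Lemma 7 applies to this window, with $w=2^j$ and $m=m_j$.

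For each $x_i$ in the window, the induction hypothesis (7) gives
$$\mathbb E\,r(\nu_i,\tfrac18)\le\beta\,2^{c(t-i)}\le\beta\,2^{2c2^j}.$$
Since $1/1024=8c$, Lemma 7 and (9) for $j+1$ yield
$$\begin{aligned}
\mathbb E\,r(S_j,\tau_j)&\le2^j\beta\,2^{2c2^j}+2^{-8c2^j}\beta\,2^{8c2^j}\\
&\le\beta\,2^{j+1}\,2^{2c2^j}\\
&\le\beta\,2^{4c2^j}.
\end{aligned}$$
The last step uses $j+1\le2^{j-12}=2c2^j$, which holds for $j\ge17$. This proves (9).

Now $S_{17}=T_t$, $\tau_{17}<1/2$ by (5), and $4c2^{17}=64$. So (9) gives (8), and (7) is proved.

For the last assertion, let $B$ be the empirical measure of $x_{w+1},\dots,x_{2w}$. Apply Lemma 7 to these balls with $m=1$ and $X=I$:
$$\mathbb E\,r(B,\tfrac12)\le|G|\Big(\sum_{i>w}2^{-ci}+2^{-8cw}\Big)\le|G|\,2^{-cw}\Big(\frac1{c\ln2}+1\Big)\le|G|\,2^{14-cw}=|G|\,2^{-N}.$$
The list fails to be expanding exactly when $r(B,\frac12)\ge1$, so Markov's inequality completes the proof. ∎

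**Proof of Theorem 1.** Compute the lists of Lemma 4, run the urn for $2w=O(N)$ steps, and output the last $w$ balls. Every random choice is a choice of a position in a list or a coin toss, so this is a random program depending only on $k$ and $N$. Proposition 8 gives the success probability.

At any time, the number of blocks is at most
$$\sum_{17\le j\le\log 2w}m_j=O(\log N\log\log N).$$
Since $L$ is an absolute constant, each ball costs $O(\log N\log\log N+\log 2k)$ operations. Finally, $N\log 2k\le N\log N+2k$. The total length is therefore $O(k+N\log N\log\log N)$. ∎

## 7. Consequences

If $B$ is the empirical measure of an expanding list, then $B^\ell$ has norm at most $2^{-\ell}$ on $\ell^2_0(G)$. Hence
$$\big|B^\ell(g)-1/|G|\big|\le2^{-\ell}\qquad\text{for all }g\in G.\tag{10}$$

**Proof of Corollary 2.** Apply Theorem 1 with parameter $N'=\lceil2n+\log(1/\varepsilon)\rceil+4=O(N)$. Multiply $N'$ independent uniform entries of the output list. The list is expanding except with probability $|G|2^{-N'}\le\varepsilon$. Given an expanding list, successive such products are independent and $\varepsilon$-uniform by (10). Without conditioning on success, each point probability of one product differs from $1/|G|$ by at most $(|G|+1)2^{-N'}\le\varepsilon/|G|$. ∎

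**Proof of Corollary 3.** Every generating set contains a generating subset of size $k\le\log|G|$. Apply Theorem 1 with $N=\lceil\log|G|\rceil+1$. The success probability is positive, so some program of the stated length computes an expanding list. By (10), every element of $G$ is a product of $N$ entries of this list. ∎

### Lower bounds

In $\mathbb Z/q\mathbb Z$ with generator $1$, a program of length $\ell$ reaches only residues of integers of absolute value at most $2^\ell$. So both reachability and nearly uniform sampling require $\log q-O(1)$ operations.

Next, consider inputs in which one entry generates $G\ne\{e\}$ and all the others equal $e$. A random program that is $\frac12$-uniform on all these inputs must use each input with probability at least $1/4$. Its length is therefore $\Omega(k)$.

Diaconis's original urn can be exponentially slower. Run it in $\mathbb Z$ from one ball labelled $1$; urns of integers are studied in [17]. The sum $\Sigma_t$ of the first $t$ labels satisfies $\mathbb E\Sigma_{t+1}=(1+2/t)\mathbb E\Sigma_t$. So $\mathbb E\Sigma_t=t(t+1)/2$, and the $t$-th label has mean $t$. Modulo $q$, this label lies in $\{1,\dots,\lfloor q/2\rfloor\}$ with probability at least $1-2t/q$. It is far from uniform until $t=\Omega(q)$.

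### An urn with independent draws

The blocks and the ordering in our rule serve only to save logarithmic factors. It is enough to draw balls independently, with probability inversely proportional to their age.

At time $t\ge2$, let $\rho_t$ be the following law. With probability $1/2$, sample from $\mu$. Otherwise, choose an earlier ball $x_i$ with probability proportional to $1/(t-i)$. Put $\rho_1=\mu$.

**Proposition 9.** *There is an absolute constant $C$ with the following property. Let $x_t$ be the product of $\ell_t=\lceil C\log^3(t+1)\rceil$ independent draws from $\rho_t$, each independently raised to the power $-1$, $0$ or $1$ with probabilities $\frac14,\frac12,\frac14$. Then the conclusions of Proposition 8 hold.*

*Proof.* Define $T_t$ from the earlier balls as before. It suffices to verify (6). Now $\nu_t=\sigma^{\ell_t}$, where $\sigma=\frac12I+\frac14(\rho_t+\rho_t^*)$ is positive semidefinite and
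$$4\langle f,(I-\sigma)f\rangle=\mathbb E_{g\sim\rho_t}\|f-gf\|^2.$$

Let $B_1,\dots,B_h$ be the factors of $T_t$, namely the block measures and $\mu$. A ball of age $a$ in window $j$ has weight $m_j/2^j\le2m_j/a$ in its block. So $\sum_bB_b\le h'\rho_t$ as measures, where both $h$ and $h'$ are $O(\log^{3/2}(t+1))$. Telescoping and the Cauchy–Schwarz inequality give
$$\|f-T_tf\|^2\le h\sum_b\mathbb E_{g\sim B_b}\|f-gf\|^2\le C_1\log^3(t+1)\,\langle f,(I-\sigma)f\rangle$$
with $C_1$ absolute.

Let $V\subseteq\ell^2_0(G)$ be the spectral subspace of $\nu_t$ for eigenvalues greater than $1/8$. On $V$ we have $I-\sigma\le(\ln8)/\ell_t$. If $C$ is large enough, then $\|T_tf\|>8^{-1/(2L)}\|f\|$ for all nonzero $f\in V$. By the min-max principle,
$$r(\nu_t,\tfrac18)=\dim V\le r\big((T_t^*T_t)^L,\tfrac18\big),$$
and Lemma 5 gives (6). ∎

### Random elements of a matrix algebra

The urn in [1] arose from work of Diaconis and Rees on supplying the MeatAxe with provably random algebra elements.

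**Corollary 10.** *Let $\mathbb F$ be a finite field, let $G\le\mathrm{GL}_d(\mathbb F)$ be given by $k$ generators, and let $\mathcal A$ be the $\mathbb F$-span of $G$. Put $N=d^2\log|\mathbb F|+\log(1/\varepsilon)+4$. An $\varepsilon$-uniform element of $\mathcal A$ can be produced with $O(k+N\log N\log\log N)$ additions, multiplications and inversions of $d\times d$ matrices.*

*Proof.* Consider the group
$$\Gamma=\left\{\begin{pmatrix}g&a\\0&I\end{pmatrix}:g\in G,\ a\in\mathcal A\right\},$$
which has order at most $|\mathbb F|^{2d^2}$. It is generated by the elements with $(g,a)=(s_i,0)$ and those with $(g,a)=(I,bI)$, where $b$ runs over a basis of $\mathbb F$ over its prime field. Apply Corollary 2 to $\Gamma$ and output the upper right block. ∎

### What remains open

We have not shown that the factor $\log\log|G|\cdot\log\log\log|G|$ can be removed, either for reachability or for sampling. It would also be useful to have a version of Lemma 5 with practical constants.
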